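\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{set}[thm]{Setting}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Uniqueness of positive standing waves in strips and ovals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for $-\Delta u+u=u^p$ on a planar strip has exactly one positive decaying solution up to translation, for every width and every $p>1,$ and that this solution is nondegenerate. Dancer obtained uniqueness for $p$ close to $1.$ We also prove uniqueness and nondegeneracy on every smooth, positively curved convex domain with an axis of symmetry. Without symmetry, we show that exactly one positive solution has a single critical point. The proofs use a hodograph transform that turns a solution into a one-parameter family of convex curves shrinking to a point. Although the equation has no scaling symmetry, a rescaling of this family is a barrier for the transformed equation.
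\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setting}
Let $p>1$ and let $\Omega\subset\R^2$ be a domain. Positive standing waves of the focusing nonlinear Schr\"odinger equation on $\Omega$ are described by the problem
\begin{equation}\label{eq:main}
-\Delta u+u=u^p\ \text{ in }\Omega,\qquad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega.
\end{equation}
A \emph{solution} always means a classical solution of~\eqref{eq:main}, tending to zero at infinity if $\Omega$ is unbounded. The linearization at $u$ is the operator
\[
L=-\Delta+1-pu^{p-1}
\]
with Dirichlet boundary conditions. For bounded $\Omega,$ its eigenvalues are denoted by $\lambda_1<\lambda_2\le\cdots.$ An \emph{oval} is a bounded convex domain whose boundary is smooth and has positive curvature.

On a disc, the solution is unique by the work of Gidas--Ni--Nirenberg~\cite{GNN} and Kwong~\cite{Kwo}. Uniqueness for equations of this type can fail on non-convex domains, and a conjecture going back to Kawohl~\cite{Kaw} and Dancer~\cite{Dan88} predicts that it holds on convex ones. Most of the progress concerns the Lane--Emden equation $-\Delta u=u^p.$ Planar domains with two orthogonal axes of symmetry are treated in~\cite{Dan88,DGP}, and least energy solutions in~\cite{Lin}. Very recently, Chen--Luo--Peng--Zhong--Zhou~\cite{CLPZZ} and Bartolucci--Cosentino--Dutta--Thizy~\cite{BCDT} proved uniqueness for the Lane--Emden equation on convex planar domains. All these arguments use scale invariance, which the linear term in~\eqref{eq:main} destroys.

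Dancer~\cite{Dan02} studied~\eqref{eq:main} on strips and, more generally, on cylinders. He proved uniqueness for $p$ close to $1,$ and deduced that a nondegenerate solution exists for most $p.$

\subsection{Statement of results}
Our first theorem removes the restrictions on $p$ for planar strips.

\begin{thm}\label{thm:strip}
Let $p>1,$ $\ell>0$ and $\Omega=\R\times(-\ell,\ell).$
\begin{enumerate}[(a)]
\item\label{it:unique} Problem~\eqref{eq:main} has exactly one solution $u$ up to translation.
\item\label{it:kernel} The kernel of $L$ in $H^1_0(\Omega)$ is spanned by $\partial_1u.$
\end{enumerate}
\end{thm}

For ovals, one reflection symmetry is enough. No assumption is made on the energy or the Morse index of the solution, or on the size of the domain.

\begin{thm}\label{thm:axis}
Let $p>1$ and let $\Omega$ be an oval that is symmetric about a line. Then~\eqref{eq:main} has exactly one solution, and $\lambda_1<0<\lambda_2.$
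\end{thm}

The symmetry serves only to show that every solution has a single critical point. Theorem~\ref{thm:axis} then follows from a result about all ovals.

\begin{thm}\label{thm:peak}
Let $p>1$ and let $\Omega$ be an oval. Exactly one solution of~\eqref{eq:main} has only one critical point. For this solution, $\lambda_1<0<\lambda_2.$
\end{thm}

\begin{rem}
By dilating the domain, the three theorems apply to $-\Delta u+\omega u=u^p$ for every $\omega>0.$
\end{rem}

The proofs run as follows. Write
\[
f(t)=t^p-t,\qquad F(t)=\frac{t^{p+1}}{p+1}-\frac{t^2}2,\qquad P=\tfrac12|\nabla u|^2+F(u),
\]
and let $\theta$ be the angle of $-\nabla u.$ When $u$ has one critical point, $(P,\theta)$ are global coordinates away from it. In these coordinates, the solution is encoded by a potential $U(P,\theta)$ that satisfies a fully nonlinear elliptic equation. Up to sign and an explicit function of $P,$ each $U(P,\cdot)$ is the support function of a convex curve. Lemma~\ref{lem:key} shows that suitably rescaled copies of $U$ are strict barriers. On a strip, sweeping with these barriers compares any two solutions. On an oval, it shows that the operator $L-2\Delta\log P$ is nonnegative, and Proposition~\ref{prop:second} deduces that $\lambda_2>0.$

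Several ingredients come from earlier work. The function $P$ is classical~\cite{Spe}, the equation for $\theta$ is used in~\cite{HN}, and potentials for the stress tensor appear in~\cite{Gui,Smy}. The values $U(0,\cdot)$ encode the image of $|\nabla u|^2ds$ under the Gauss map of $\partial\Omega.$ The idea of comparing solutions through this measure is due to~\cite{BCDT,CLPZZ}. The passage from $L$ to $L-2\Delta\log P$ is a transformation of Moutard type. The count of boundary sign changes of a second eigenfunction follows Lin~\cite{Lin}, and the continuation argument follows~\cite{Dan88,DGP,Lin}. We also use a nodal argument of Cabr\'e--Chanillo~\cite{CC} and comparison with one-dimensional solutions as in Chen--Huang~\cite{CH}.

\subsection{Directions for future research}
We do not prove uniqueness on an arbitrary oval. Theorem~\ref{thm:peak} reduces that problem to the following.

\begin{qu}
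Does every solution of~\eqref{eq:main} on an oval have only one critical point?
\end{qu}

The equation $-\Delta u+\omega u=u^p$ also has positive solutions for negative $\omega,$ as long as $-\Delta+\omega$ is positive. The inequality of Lemma~\ref{lem:key} fails in this range, and our method does not apply.

\begin{qu}
Do the three theorems hold for these negative frequencies?
\end{qu}

\subsection{Outline}
Section~\ref{sec:background} collects standard facts. Section~\ref{sec:hodograph} constructs the hodograph potential, and Section~\ref{sec:rescaling} proves the barrier and comparison results. Theorem~\ref{thm:strip} is proved in Section~\ref{sec:strip}, Theorem~\ref{thm:peak} in Section~\ref{sec:oval}, and Theorem~\ref{thm:axis} in Section~\ref{sec:axis}.

\section{Background}\label{sec:background}

\subsection{Positive solutions}
On an oval or a strip, a solution is real analytic in $\Omega$ and of class $C^{3,\alpha}$ up to the boundary for some $\alpha>0.$ Its maximum is at least $1,$ and its gradient does not vanish on $\partial\Omega.$ We write $u_i=\partial_iu.$ The following results are known.

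\begin{prop}\label{prop:known}\mbox{}
\begin{enumerate}[(a)]
\item\label{it:gnn} \cite{GNN} If an oval is symmetric about $\{x_2=0\},$ every solution is even in $x_2,$ and $u_2<0$ for $x_2>0.$
\item\label{it:bn} \cite{BN,CCW,LTW} On $\R\times(-\ell,\ell)$ a solution exists. After a translation, every solution is even in each variable, and $u_i<0$ for $x_i>0,$ $i=1,2.$
\item\label{it:disc} \cite{GNN,Kwo} On a disc there is exactly one solution. Its only critical point is the center.
\item\label{it:gs} \cite{GS} The solutions on a smooth compact family of ovals are uniformly bounded.
\end{enumerate}
\end{prop}

Since $f'(0)<0,$ solutions on a strip decay exponentially together with their gradients. So do the elements of $\ker L\subset H^1_0.$

We also use the following local fact. Let $v\not\equiv0$ be an analytic solution of $\Delta v+Wv=0$ that vanishes to order $k\ge1$ at a point. Then its leading Taylor polynomial there is harmonic. Its nearby zero set consists of $2k$ analytic arcs leaving the point, across which $v$ changes sign.

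\subsection{Support functions}
Write $n=(\cos\theta,\sin\theta)$ and $\tau=(-\sin\theta,\cos\theta).$ A function $h$ on $S^1$ is the support function of a compact convex set if and only if $h+h''$ is a nonnegative measure. Every nonnegative measure $\nu$ with $\int n\,d\nu=0$ arises in this way. If the set has interior, its Steiner point $z=\frac1\pi\int hn\,d\theta$ satisfies $h-z\cdot n>0.$ See~\cite{Sch}.

\begin{lemma}\label{lem:signs}
Let $g\in C^2(S^1).$ Suppose $g+g''\le0$ on an open arc $J$ of length at most $\pi,$ possibly empty, and $g+g''\ge0$ elsewhere. Then $\int g\,d\nu\ge0$ for every nonnegative measure $\nu$ with $\int n\,d\nu=0.$
\end{lemma}

\begin{proof}
Write $\nu=h+h'',$ so that $\int g\,d\nu=\int h(g+g'')\,d\theta.$ We may translate the convex set with support function $h.$ If $J$ is empty, we arrange that $h\ge0.$ Otherwise, let $J=(\theta_1,\theta_2).$ If $J$ has length $\pi,$ the identity $\int(g+g'')\sin(\theta-\theta_1)\,d\theta=0$ forces $g+g''=0.$

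In the remaining case, translate so that $h(\theta_1)=h(\theta_2)=0.$ Then $h\le0$ on $J$ by sublinearity. The two supporting lines contain points $-r_1\tau(\theta_1)$ and $r_2\tau(\theta_2)$ of the set, with $r_1,r_2\ge0.$ Hence $h\ge0$ on $[\theta_1-\pi,\theta_1]\cup[\theta_2,\theta_2+\pi],$ which is the complement of $J.$
\end{proof}

\subsection{Conservation laws}
Let $u$ be a solution. Away from its critical points, write
\[
q=|\nabla u|,\qquad\nabla u=-q\,n(\theta).
\]
Symmetry of the Hessian gives $\partial_\tau q=q\,\partial_n\theta,$ and the equation gives $\partial_nq+q\,\partial_\tau\theta=f(u).$ Therefore,
\begin{equation}\label{eq:CR}
\partial_nP=-q^2\partial_\tau\theta,\qquad\partial_\tau P=q^2\partial_n\theta.
\end{equation}
That is, $\nabla P$ is the rotation of $q^2\nabla\theta$ by $\pi/2.$ In particular,
\begin{equation}\label{eq:div}
\dv(q^2\nabla\theta)=0,\qquad\dv(q^{-2}\nabla P)=0.
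\end{equation}
Write $H=D^2u.$ Then $\nabla P=(H+f(u))\nabla u,$ and $H^2+f(u)H=-(\det H)I$ by the Cayley--Hamilton theorem. Hence,
\begin{equation}\label{eq:CH}
H\nabla P=-(\det H)\nabla u,\qquad\Delta P=-2\det H.
\end{equation}
At a critical point of $u,$ we have $D^2P=-(\det H)I.$

For any function $u,$ the exterior derivative of the vector valued form $P\,dx-\nabla u\,du$ is $(\Delta u+f(u))(-u_2,u_1)\,dx_1\wedge dx_2.$ So, a solution determines a map $Y:\overline\Omega\to\R^2,$ up to a constant, by
\begin{equation}\label{eq:Y}
dY=P\,dx-\nabla u\,du.
\end{equation}

\section{The hodograph potential}\label{sec:hodograph}

\subsection{The transformed equation}
For $P>0,$ let $M(P)$ be the unique positive root of $F(M)=P.$ Note that $f(M(P))>0.$ For $0\le t<M(P),$ set
\[
q(P,t)=\sqrt{2(P-F(t))},\qquad A(P,t)=\int_0^tq(P,s)\,ds,\qquad B(P,t)=\int_0^t\frac{ds}{q(P,s)^3}.
\]
Thus $A_{PP}=-B,$ and $q(P,u)=|\nabla u|$ along a solution. The functions $A$ and $A_P$ extend continuously to $t=M(P).$ Put $a(P)=A(P,M(P)).$ Then $a$ is smooth, $a'(P)=A_P(P,M(P))>0,$ and $a$ has a positive limit $a(0)$ at zero.

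As $t$ runs over $[0,M(P)),$ the function $B$ increases from $0$ to $\infty.$ So, we may define $\Phi:(0,\infty)\times[0,\infty)\to[0,\infty)$ by
\[
\Phi(P,B(P,t))=A(P,t).
\]
Denoting the second variable by $\beta,$ we have
\begin{equation}\label{eq:Phi}
\Phi(P,0)=0,\qquad\Phi<a,\qquad\Phi_\beta=q^4,\qquad\Phi_P=A_P-q^4B_P.
\end{equation}

\begin{dfn}
The \emph{hodograph map} of a solution is $(P,\theta).$ Where $P>0$ and $\nabla u\ne0,$ the \emph{hodograph potential} is
\[
U=Z\cdot n+A(P,u),\qquad Z=Px-Y.
\]
\end{dfn}

\begin{lemma}\label{lem:U}
Wherever $(P,\theta)$ are local coordinates,
\begin{gather*}
U_P=x\cdot n+A_P(P,u),\qquad U_\theta=Z\cdot\tau,\qquad U_{P\theta}=x\cdot\tau,\\
U_{PP}=-B(P,u),\qquad U+U_{\theta\theta}=A(P,u).
\end{gather*}
In particular, $U+U_{\theta\theta}=\Phi(P,-U_{PP}).$
\end{lemma}

\begin{proof}
By~\eqref{eq:Y}, we have $dZ=x\,dP-qn\,du.$ Since $dA=A_P\,dP+q\,du,$ this gives the first derivatives. Since $n\cdot dx=-du/q,$ we obtain
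\[
dU_P=A_{PP}\,dP+x\cdot\tau\,d\theta,\qquad dU_\theta=x\cdot\tau\,dP-Z\cdot n\,d\theta.\qedhere
\]
\end{proof}

Suppose $u$ has finitely many critical points. At any other point $y\in\Omega,$ equation~\eqref{eq:CR} shows that the leading non-constant Taylor terms of $P/q(y)^2$ and $\theta$ are conjugate harmonic polynomials, of some degree $k\ge1.$ So, the hodograph map is open and has local degree $-k$ at $y.$ It is a local diffeomorphism there if and only if $k=1.$ Wherever the map is proper, the number of preimages, counted with multiplicity $k,$ is locally constant.

\subsection{Ovals}
Parameterize the boundary of an oval by the angle $\theta$ of the outer normal. Let $\rho(\theta)$ be the radius of curvature, and let $\Pi(\theta)>0$ be the boundary value of $P.$

\begin{lemma}\label{lem:oval}
Let $u$ be a solution on an oval with finitely many critical points. Let $c_1$ be the least value of $F(u)$ at a critical point.
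\begin{enumerate}[(a)]
\item\label{it:lower} If $c_1>0,$ then $P>0$ on $\overline\Omega,$ and the hodograph map is a diffeomorphism from $\{P<c_1\}\subset\overline\Omega$ onto $\{\Pi(\theta)\le P<c_1\}.$
\item\label{it:single} If $u$ has only one critical point $x_0,$ then $0<\min\Pi\le P<c_1$ on $\overline\Omega\setminus\{x_0\},$ and $D^2u(x_0)$ is negative definite.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:div}, the extrema of $P$ are attained only on $\partial\Omega$ or at critical points of $u.$ By~\eqref{eq:CR}, we have $\partial_nP=-q^2/\rho<0$ on $\partial\Omega,$ so the maximum is not attained there. This proves the inequalities for $P$ in both parts.

The hodograph map is proper from $\{P<c_1\}$ to $(0,c_1)\times S^1.$ Points with small $P$ have no preimage. Hence, no point below the graph of $\Pi$ has one. By openness, no interior point is mapped to the graph. At a boundary point, the map is a local diffeomorphism onto the upper side of the graph. So, points just above the graph have exactly one preimage, and the same then holds for all points above it. This proves~\ref{it:lower}.

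In~\ref{it:single}, suppose $e\ne0$ lies in the kernel of $D^2u(x_0).$ Then at least four zero arcs of $\partial_eu$ leave $x_0.$ But by~\ref{it:lower}, the zero set consists of $x_0$ and two curves on which $\theta$ is constant, a contradiction.
\end{proof}

\begin{set}\label{set:oval}
Let $u$ be a solution on an oval with one critical point $x_0,$ and put $P_*=F(u(x_0)).$ On the boundary, let $h=x\cdot n$ and $G=Y\cdot n.$ Since $dY=\Pi\rho\,\tau\,d\theta$ there, $G+G''=\Pi\rho>0.$ Choose the constant in $Y$ so that the Steiner point of $G$ is zero. Thus $G>0.$ Choose the origin of the $x$-plane so that $Z(x_0)=0.$ Extend $U$ to $[0,P_*]\times S^1$ by
\[
U=Ph-G\quad\text{for }0\le P\le\Pi(\theta),\qquad U(P_*,\cdot)=a(P_*).
\]
\end{set}

The extension is continuous. Below the graph of $\Pi,$ it satisfies $U+U_{\theta\theta}=(P-\Pi)\rho\le0.$ By Lemma~\ref{lem:U}, its derivatives up to second order match along the graph. So, $U$ is $C^2$ for $P<P_*,$ and
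\begin{equation}\label{eq:system}
U_{PP}\le0,\qquad U+U_{\theta\theta}\le\Phi(P,-U_{PP}),\quad\text{with equality if }U_{PP}<0.
\end{equation}
Moreover, $U_{PP}=0$ exactly where $P\le\Pi(\theta).$ Uniformly as $P\to P_*,$
\begin{equation}\label{eq:top}
U_P\to x_0\cdot n+a'(P_*).
\end{equation}

\subsection{Strips}
\begin{set}\label{set:strip}
Let $u$ be a solution on $\R\times(-\ell,\ell)$ that is even in both variables. Its only critical point is $x_0=0.$ Normalize $Y(0)=0,$ and put
\[
P_*=F(u(0)),\qquad T=P(0,\ell),\qquad b=\int_0^\infty P(s,\ell)\,ds>0.
\]
The \emph{slits} are the segments $\{0<P\le T,\ \theta=\pm\pi/2\}.$
\end{set}

The Hopf lemma, applied to $u_1$ and $u_2,$ shows that $D^2u(0)$ is negative definite.

\begin{lemma}\label{lem:strip}
In Setting~\ref{set:strip}, the hodograph map is a diffeomorphism from $\Omega\setminus\{0\}$ onto the complement of the slits in $(0,P_*)\times S^1.$ The potential extends continuously to $[0,P_*]\times S^1.$ It is even and $\pi$-periodic in $\theta,$ and it is concave and $C^1$ in $P>0.$ It satisfies~\eqref{eq:top} and $U(P_*,\cdot)=a(P_*).$ Off the slits, it satisfies~\eqref{eq:system} with $U_{PP}<0.$ Furthermore, the following hold.
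\begin{enumerate}[(a)]
\item\label{it:slit} On the slits, $U=P\ell.$ For $P>T,$ we have $U(P,\pi/2)<P\ell.$
\item\label{it:kink} The left derivative $U_\theta(P,\pi/2-)$ is positive for $P<T$ and zero for $P\ge T.$
\item\label{it:bottom} As $P\to0,$ uniformly for $0\le\theta\le\pi/2,$
\[
U=P\ell\sin\theta-(b+o(1))\cos\theta,\qquad PU_P=P\ell+o(1)\cos\theta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the quarter $S=(0,\infty)\times(0,\ell),$ we have $0<\theta<\pi/2.$ On the lower side $\theta=0,$ and on the other two sides $\theta=\pi/2.$ By~\eqref{eq:div} and the Hopf lemma, $\nabla\theta\ne0$ on the three open sides. By~\eqref{eq:CR}, the function $P$ decreases strictly from $P_*$ to $0$ along both paths in $\partial S$ from the origin to infinity. The maximum principle gives $0<P<P_*$ in $S.$ So, the hodograph map is proper from $S$ to $(0,P_*)\times(0,\pi/2).$ Points near the side $\theta=0$ have one preimage, and hence the map is a diffeomorphism. It extends to a homeomorphism from $\overline S\setminus\{0\}$ onto $(0,P_*)\times[0,\pi/2].$ Reflection and Lemma~\ref{lem:U} give the general assertions, except for continuity at $P=0,$ which follows from~\ref{it:bottom}.

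By~\eqref{eq:Y}, the component $Y_2$ vanishes on $\{x_2=0\}$ and is constant on $\{x_2=\ell\}.$ Letting $x_1\to\infty$ shows that this constant is zero. So, $U=P\ell$ on the slits, and strict concavity for $P>T$ gives~\ref{it:slit}. At the boundary point $(x_1,\ell),$
\[
U_\theta=Y_1-Px_1=\int_0^{x_1}\bigl(P(s,\ell)-P(x_1,\ell)\bigr)\,ds.
\]
Together with symmetry, this gives~\ref{it:kink}. It also shows that $U_\theta(P,\pi/2-)\to b$ as $P\to0.$

In this limit, $u\to0$ and $P|x|\to0$ uniformly. In particular, $U+U_{\theta\theta}=A(P,u)=o(1).$ Integrating this equation from $\theta=\pi/2$ gives the first formula of~\ref{it:bottom}. The second follows from $|U_{P\theta}|\le|x|$ and $U_P(P,\pi/2)=\ell.$
\end{proof}

\begin{rem}\label{rem:convex}
In both settings, put $V=a(P)-U.$ For $0<P<P_*,$ the measure $V+V_{\theta\theta}$ is nonnegative with positive density, by~\eqref{eq:Phi},~\eqref{eq:system} and Lemma~\ref{lem:strip}\ref{it:kink}. So, $V(P,\cdot)$ is the support function of a convex set with interior. For a strip, this set is centrally symmetric, and thus $V>0.$
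\end{rem}

\subsection{The linearized equations}
In both settings, write $\sigma=P_*-P.$ Use polar coordinates about $x_0$ with radius $r.$ Since $D^2u(x_0)$ is definite, the functions $\sqrt\sigma/r,$ $q/r$ and $\theta$ are smooth up to $r=0.$ The first two are positive there, and $\theta$ restricts to a diffeomorphism of the circle $\{r=0\}.$ Consequently, $x$ and $q/\sqrt\sigma$ are smooth functions of $(\sqrt\sigma,\theta)$ up to $\sigma=0.$

Define
\[
\HH w=w+w_{\theta\theta}+q^4w_{PP},\qquad L^*=L-2\Delta\log P.
\]

\begin{lemma}\label{lem:intertwine}
We have $L^*(u_i/P)=0$ for $i=1,2.$ For a smooth function $w$ on an open subset of $\Omega\setminus\{x_0\},$
\begin{align}
L(-qw_P)&=q|\nabla\theta|^2(\HH w)_P,\label{eq:int1}\\
L^*\bigl(-qP(w/P)_P\bigr)&=qP|\nabla\theta|^2(\HH w/P)_P.\label{eq:int2}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{eq:CH},
\[
\Delta\frac{u_i}P=-\frac{u_i}P\left(f'(u)-\frac{4\det H}P-\frac{2|\nabla P|^2}{P^2}\right)=-\frac{u_i}P\bigl(f'(u)+2\Delta\log P\bigr).
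\]
This is the first claim. Put $L_0=L,$ $L_1=L^*$ and $v=qP^{-k}$ for $k=0,1.$ The operator $L_k$ annihilates $v\cos\theta$ and $v\sin\theta,$ so $L_kv=-v|\nabla\theta|^2.$ By~\eqref{eq:CR} and~\eqref{eq:div},
\begin{align*}
-L_k(v\psi)&=v^{-1}\dv(v^2\nabla\psi)+v|\nabla\theta|^2\psi\\
&=v|\nabla\theta|^2\left(\psi+\psi_{\theta\theta}+P^{2k}\bigl(P^{-2k}q^4\psi_P\bigr)_P\right).
\end{align*}
Take $\psi=-w_P$ for $k=0,$ and $\psi=w-Pw_P$ for $k=1.$
\end{proof}

For a function $\varphi$ that is smooth also at $x_0,$ define
\[
I\varphi(P,\theta)=\int_P^{P_*}\frac\varphi q(P',\theta)\,dP'.
\]
Near $x_0,$ this is $\sqrt\sigma$ times a smooth function of $(\sqrt\sigma,\theta).$ So, $\HH I\varphi\to0$ as $P\to P_*,$ and~\eqref{eq:int1} gives
\begin{equation}\label{eq:HI}
\HH I\varphi=-\int_P^{P_*}\frac{L\varphi}{q|\nabla\theta|^2}\,dP'.
\end{equation}

\section{Rescaling the potential}\label{sec:rescaling}

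\subsection{A one-dimensional inequality}
The rescaling is governed by the exponent $\Lambda(P)=Pa'(P)/a(P).$

\begin{lemma}\label{lem:Lambda}
We have $0<\Lambda<1$ and $\Lambda'>0.$
\end{lemma}

\begin{proof}
Write $I_k=\int_0^{M}s^k/q\,ds$ and $R=I_{p+1}/I_2,$ where $M=M(P)$ and $q=q(P,s).$ Integration by parts gives $a=\int_0^Msf/q\,ds=I_{p+1}-I_2,$ so $R>1.$ Also, $Pa'=a/2+\int_0^MF/q\,ds.$ Hence,
\begin{equation}\label{eq:Lambda}
\Lambda=\frac12+\frac1{p+1}-\varepsilon,\qquad\varepsilon=\left(\frac12-\frac1{p+1}\right)\frac1{R-1}>0.
\end{equation}
It remains to show that $R'>0.$ Substitute $s=My.$ Then $R/M^{p-1}$ is the mean of $y^{p-1}$ over $(0,1)$ with respect to the weight
\[
\frac{y^2}{\sqrt{(1-y^{p+1})(k-r(y))}},\qquad k=\frac{2M^{p-1}}{p+1}>1,\qquad r(y)=\frac{1-y^2}{1-y^{p+1}}.
\]
The function $r$ is decreasing, because $y^2$ is a concave function of $y^{p+1}.$ So, for $k_1<k_2,$ the weight for $k_2$ divided by the weight for $k_1$ increases with $y.$ By Chebyshev's inequality, the mean is nondecreasing in $k.$ Since $M'>0,$ the lemma follows.
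\end{proof}

\begin{lemma}\label{lem:key}
Let $0<P\le c$ and $0<t<M(P).$ Then
\[
m_c(P,t):=\Lambda(c)A-PA_P+q^4\bigl((2-\Lambda(c))B+PB_P\bigr)>0.
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ and $\varepsilon$ take their values at $c.$ By~\eqref{eq:Lambda},
\[
j(s):=(\Lambda-\tfrac12)sf(s)-F(s)=\varepsilon s^2\bigl(R(c)-s^{p-1}\bigr).
\]
We have $m_c=W+q^4W_{PP}$ for $W=\Lambda A-PA_P,$ where the derivatives are taken at fixed $t.$ Integration by parts gives
\[
W=\int_0^t\frac{j(s)}{q(P,s)}\,ds+(\Lambda-\tfrac12)\,t\,q(P,t).
\]
Since $q+q^4q_{PP}=0,$ the last term does not contribute to $m_c,$ and
\[
m_c=\int_0^tj(s)\left(\frac1{q(P,s)}+\frac{3q(P,t)^4}{q(P,s)^5}\right)ds.
\]
This is positive for $t\le s_0:=R(c)^{1/(p-1)}.$ Note that $s_0>1.$ For $s_0\le t<M(P),$ differentiation gives
\[
\frac{\partial}{\partial t}\frac{m_c}{q^4}=\frac{4f\mu}{q^6},\qquad\mu(t):=\int_0^t\frac jq\,ds+\frac{j(t)\,q(P,t)}{f(t)},\qquad\mu'=\left(\frac jf\right)'q.
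\]
On this interval, $f>0,$ and
\[
\frac{j}{f}=-\varepsilon t\left(1-\frac{R(c)-1}{t^{p-1}-1}\right)
\]
is decreasing. Therefore, $\mu(t)\ge\mu(M(P))=\varepsilon I_2(P)\bigl(R(c)-R(P)\bigr)\ge0.$ So, $m_c/q^4$ is nondecreasing on $[s_0,M(P))$ and stays positive.
\end{proof}

\subsection{Sweeping}
For a potential $U$ and $0<c\le P_*,$ define
\[
U^c(P,\theta)=K_c\,U\!\left(\frac{PP_*}c,\theta\right),\qquad K_c=\frac{a(c)}{a(P_*)},\qquad0\le P\le c.
\]
Then $U^c(c,\cdot)=a(c).$ By Lemma~\ref{lem:Lambda}, we have $c/P_*<K_c<1$ for $c<P_*.$ Below, a tilde marks the objects associated to a second solution $\tilde u.$

\begin{lemma}\label{lem:contact}
Let $0<c<\tilde P_*$ and $z\in\R^2.$ Suppose $D=\tilde U^c-U-Pz\cdot n$ has a local minimum equal to zero at a point with $0<P<\min(c,P_*),$ near which $U$ and $\tilde U^c$ are $C^2.$ Then $U_{PP}=\tilde U^c_{PP}=0$ at this point.
\end{lemma}

\begin{proof}
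Fix $0<P_1<\tilde P_*$ and $\beta_1>0,$ and consider the function
\[
c\mapsto\frac{\Phi(P,\beta)}{\tilde K_c},\qquad P=\frac{cP_1}{\tilde P_*},\qquad\beta=\frac{\tilde K_c\tilde P_*^2}{c^2}\beta_1.
\]
By~\eqref{eq:Phi} and Lemma~\ref{lem:key}, its derivative with respect to $\log c$ is
\[
\frac{P\Phi_P+(\Lambda(c)-2)\beta\Phi_\beta-\Lambda(c)\Phi}{\tilde K_c}=-\frac{m_c}{\tilde K_c}<0.
\]
So, $\tilde K_c\Phi(P_1,\beta_1)<\Phi(P,\beta)$ for $c<\tilde P_*.$ By~\eqref{eq:system},
\begin{equation}\label{eq:barrier}
\tilde U^c+\tilde U^c_{\theta\theta}\le\Phi(P,-\tilde U^c_{PP}),\quad\text{strictly if }\tilde U^c_{PP}<0.
\end{equation}
At the minimum, $U_{PP}\le\tilde U^c_{PP}\le0.$ If $U_{PP}<0,$ then~\eqref{eq:barrier} and the strict monotonicity of $\Phi$ in $\beta$ give
\[
\tilde U^c+\tilde U^c_{\theta\theta}<\Phi(P,-U_{PP})=U+U_{\theta\theta}.
\]
This contradicts $D+D_{\theta\theta}\ge0.$
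\end{proof}

\begin{prop}\label{prop:compare}
Let $u,\tilde u$ be as in Setting~\ref{set:strip}, on the same strip, with $\tilde b\le b.$ Then $\tilde P_*\le P_*,$ and $\tilde U^c\ge U$ on $[0,c]\times S^1$ for $0<c\le\tilde P_*.$
\end{prop}

\begin{proof}
By symmetry, we may take $0\le\theta\le\pi/2.$ Let $\mathcal C$ be the set of $c\in(0,\min(P_*,\tilde P_*))$ such that $D_c=\tilde U^c-U$ is positive for $0<P\le c.$

By concavity, $\tilde U^c\ge-\tilde K_c\tilde b\cos\theta+Pa(c)/c.$ As $c\to0,$ Lemma~\ref{lem:strip}\ref{it:bottom} therefore gives
\[
D_c\ge\bigl(b-\tilde K_c\tilde b-o(1)\bigr)\cos\theta+P\left(\frac{a(c)}c-\ell\right).
\]
Since $\tilde K_c\to a(0)/a(\tilde P_*)<1,$ all small $c$ belong to $\mathcal C.$ Locally uniformly in $c,$ the same lemma gives
\[
D_c=\left(\frac{\tilde K_c\tilde P_*}c-1\right)P\ell\sin\theta+\bigl(b-\tilde K_c\tilde b+o(1)\bigr)\cos\theta\qquad\text{as }P\to0.
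\]
This is positive for small $P>0.$ Hence $\mathcal C$ is open.

To see that $\mathcal C$ is closed, suppose $D_c\ge0$ vanishes at a point with $P>0.$ Since $D_c(c,\cdot)=V(c,\cdot)>0,$ we have $P<c.$ The point is not on a slit of $\tilde U^c,$ because $\tilde U^c>P\ell\ge U$ there. If it were on a slit of $U,$ then $D_c$ would be strictly concave in $P$ just below the point, with $D_c=\partial_PD_c=0$ at the point. This contradicts $D_c\ge0.$ Off the slits, Lemma~\ref{lem:contact} gives a contradiction. So, $\mathcal C$ is the whole interval.

Suppose $P_*<\tilde P_*,$ and let $c=P_*.$ By continuity, $D_c\ge0.$ At $P=c,$ we have $D_c=0,$ and by~\eqref{eq:top},
\[
\partial_PD_c=\frac{a(c)}c\bigl(\Lambda(\tilde P_*)-\Lambda(c)\bigr)>0.
\]
This is impossible. So, $\tilde P_*\le P_*,$ and the case $c=\tilde P_*$ follows by continuity.
\end{proof}

\begin{prop}\label{prop:chi}
In Settings~\ref{set:oval} and~\ref{set:strip}, the function
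\[
\chi=PU_P-\Lambda(P_*)U-Px_0\cdot n
\]
is positive on $\overline\Omega\setminus\{x_0\},$ and $\HH\chi<0$ in $\Omega\setminus\{x_0\}.$ In Setting~\ref{set:oval}, we also have $\chi-P\chi_P>0$ on $\partial\Omega.$
\end{prop}

\begin{proof}
Let $z_c$ be the Steiner point of $V(c,\cdot).$ We claim that
\[
D_c=U^c-U-\frac Pc\,z_c\cdot n\ge0\qquad\text{on }[0,c]\times S^1,\quad0<c<P_*.
\]
For a strip, $z_c=0,$ and this is Proposition~\ref{prop:compare}. For an oval, $D_c(0,\cdot)=(1-K_c)G>0,$ and $D_c(c,\cdot)>0$ by Remark~\ref{rem:convex}. As $c\to0,$ we have $z_c\to0,$ and the concavity of $U^c$ gives
\[
D_c\ge\left(1-\frac Pc\right)(1-K_c)G+\frac Pc\bigl(a(c)+G\bigr)-o(1)>0.
\]
Suppose there is a first $c<P_*$ for which $D_c$ has a zero $(P,\theta).$ Then $0<P<c.$ By Lemma~\ref{lem:contact}, the function $D_c(\cdot,\theta)$ is affine on $[0,P].$ It vanishes with its derivative at $P,$ so $D_c(0,\theta)=0,$ a contradiction. The claim follows.

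By~\eqref{eq:top}, we have $z_c=(P_*-c)x_0+o(P_*-c).$ So, $P_*D_c/(P_*-c)\to\chi$ as $c\to P_*,$ and $\chi\ge0$ for $0<P<P_*.$ By Lemma~\ref{lem:U},
\[
\HH U=A-q^4B,\qquad\HH U_P=A_P-q^4B_P.
\]
Hence $\HH\chi=-m_{P_*}(P,u)<0$ in $\Omega\setminus\{x_0\}.$ In particular, $\chi$ has no zero there.

On the boundary of a strip, $\chi=(1-\Lambda(P_*))P\ell>0.$ For an oval, $\chi-P\chi_P=\Lambda(P_*)G>0$ on the graph of $\Pi.$ Since $\chi$ is $C^1$ and nonnegative on both sides of the graph, it cannot vanish there.
\end{proof}

\section{Solutions on a strip}\label{sec:strip}

\begin{proof}[Proof of Theorem~\ref{thm:strip}\ref{it:unique}]
By Proposition~\ref{prop:known}\ref{it:bn}, it suffices to compare two solutions $u,\tilde u$ as in Setting~\ref{set:strip}. We may assume $\tilde b\le b.$ By Proposition~\ref{prop:compare}, we have $D=\tilde U-U\ge0$ for $P\le\tilde P_*.$

If $\tilde T<T,$ then $D(P,\pi/2)<0$ for $P$ slightly larger than $\tilde T,$ by Lemma~\ref{lem:strip}\ref{it:slit}. If $T<\tilde T,$ then $D(T,\pi/2)=0$ and $D_\theta(T,\pi/2-)>0,$ by Lemma~\ref{lem:strip}\ref{it:kink}. Both contradict $D\ge0.$ So, $T=\tilde T.$

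On $\{T<P<\tilde P_*\},$ subtracting the equations of Lemma~\ref{lem:U} gives
\[
D_{\theta\theta}+kD_{PP}=-D\le0,
\]
where $k$ is a mean value of $\Phi_\beta.$ The coefficient $k$ is positive and continuous up to $P=T.$ At $(T,\pi/2),$ we have $D=D_P=0.$ By the strong maximum principle and the Hopf lemma, $D=0$ on $\{T<P<\tilde P_*\}.$ By Lemma~\ref{lem:U}, the potential determines both $u$ and $x$ as functions of $(P,\theta).$ So, $u=\tilde u$ on an open set, and hence everywhere by analyticity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strip}\ref{it:kernel}]
Let $\varphi\in\ker L.$ We may assume $\varphi$ is even or odd in each variable. On $\Omega\cap\{x_i>0\},$ the function $-u_i$ is a positive solution of $Lv=0.$ So, if $\varphi\ne0$ is odd in $x_i,$ it is a ground state of $L$ there. For $i=1,$ it is then a multiple of $u_1.$ For $i=2,$ Green's formula gives $\int_{\{x_2=\ell\}}u_2\,\partial_2\varphi=0,$ contrary to the Hopf lemma.

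Assume now that $\varphi$ is even in both variables, and let $w=I\varphi.$ By~\eqref{eq:HI}, we have $\HH w=0.$ Linearizing~\eqref{eq:Y}, we obtain a map $\dot Y$ with
\[
d\dot Y=(\nabla u\cdot\nabla\varphi+f(u)\varphi)\,dx-\nabla u\,d\varphi-\nabla\varphi\,du,\qquad\dot Y(0)=0.
\]
Using $dP=q\,(dq-f(u)\,n\cdot dx),$ we compute
\[
d(\dot Y\cdot n-q\varphi)=\dot Y\cdot\tau\,d\theta-\frac\varphi q\,dP.
\]
Hence $w=\dot Y\cdot n-q\varphi$ and $w_\theta=\dot Y\cdot\tau.$ As in Lemma~\ref{lem:strip}, the component $\dot Y_2$ vanishes on $\partial\Omega,$ and $\dot Y$ tends to a vector $(\dot b,0)$ as $x_1\to\infty.$ So, $w=0$ on the slits. Integrating $w_\theta$ from $\pi/2,$ and using Lemma~\ref{lem:strip}\ref{it:bottom} for $\chi,$ we find that as $P\to0,$
\begin{equation}\label{eq:wbottom}
w=(\dot b+o(1))|\cos\theta|,\qquad\chi\ge(\Lambda(P_*)b+o(1))|\cos\theta|.
\end{equation}
Changing the sign of $\varphi$ if necessary, we assume $\dot b\ge0.$

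Next, we expand at $\sigma=0.$ Write
\[
\chi=d(P)+\Lambda(P_*)V-PV_P,\qquad d(P)=a(P)\bigl(\Lambda(P)-\Lambda(P_*)\bigr).
\]
By Lemma~\ref{lem:Lambda}, there is $\delta>0$ with $d\le-\delta\sigma$ for small $\sigma.$ By Lemma~\ref{lem:U},
\[
-V_P=x\cdot n-\int_u^{M(P)}\frac{ds}{q(P,s)}=x\cdot n-\frac q{f(u(0))}+O(|x|^3)=\frac{|x|^2\det D^2u(0)}{q\,f(u(0))}+O(|x|^3).
\]
The Taylor series of $u$ and $\varphi$ at the origin contain only terms of even degree. It follows that
\begin{equation}\label{eq:wtop}
\chi=\alpha(\theta)\sigma^{1/2}+d+O(\sigma^{3/2}),\qquad w=\alpha_1(\theta)\sigma^{1/2}+O(\sigma^{3/2}),
\end{equation}
with $\alpha,\alpha_1$ continuous and $\alpha>0.$ In particular, $w/\chi$ extends continuously to $\sigma=0.$

Suppose $\kappa=\sup(-w/\chi)$ is positive. By~\eqref{eq:wbottom}, it is attained at a point with $P>0.$ This point is not on a slit, where $w=0.$ It does not correspond to a point of $\Omega\setminus\{0\},$ because $\HH(\kappa\chi+w)<0$ there. If it is $(P_*,\theta_0),$ then~\eqref{eq:wtop} gives
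\[
(\kappa\chi+w)(P,\theta_0)=\kappa d+O(\sigma^{3/2})<0
\]
for small $\sigma,$ which contradicts the definition of $\kappa.$

Thus $w\ge0.$ At $(T,\pi/2),$ we have $w=0$ and $w_P=-\varphi/q=0.$ By the strong maximum principle and the Hopf lemma, $w=0$ for $P>T.$ So, $\varphi$ vanishes on an open set, and hence everywhere.
\end{proof}

\section{Solutions with one critical point}\label{sec:oval}

\subsection{Positivity of the transformed operator}
In Setting~\ref{set:oval}, the potential of $L^*$ is H\"older continuous on $\overline\Omega,$ by~\eqref{eq:CH}.

\begin{prop}\label{prop:dual}
In Setting~\ref{set:oval}, the operator $L^*$ is nonnegative on $H^1_0(\Omega).$
\end{prop}

\begin{proof}
Suppose not. Since a point has zero capacity, there is $c\in(\max\Pi,P_*)$ such that the first Dirichlet eigenvalue of $L^*$ on the annulus $\Omega'=\Omega\cap\{P<c\}$ is negative. Let $\zeta>0$ be the eigenfunction, and define
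\[
w=P\int_P^c\frac\zeta{qP'}\,dP'.
\]
Then $w>0$ for $P<c,$ and $\zeta=-qP(w/P)_P.$ By~\eqref{eq:int2}, the function $\HH w/P$ is strictly decreasing in $P.$ At $P=c,$ we have $\HH w=q^4w_{PP}=-q^3\zeta_P\ge0.$ So, $\HH w>0$ in $\Omega'.$

Consider the maximum of $w/\chi$ on $\overline{\Omega'},$ which is positive. It is not attained at $P=c.$ It is not attained in $\Omega',$ since $\HH\chi<0<\HH w.$ On $\partial\Omega,$ we have $\zeta=0,$ so Proposition~\ref{prop:chi} gives
\[
\frac{w_P}w=\frac1P>\frac{\chi_P}\chi.
\]
Thus $w/\chi$ increases into the domain, and the maximum is not attained on $\partial\Omega$ either. This is a contradiction.
\end{proof}

\subsection{The second eigenvalue}
\begin{prop}\label{prop:second}
In Setting~\ref{set:oval}, we have $\lambda_1<0<\lambda_2.$
\end{prop}

\begin{proof}
Since $Lu=-(p-1)u^p,$ we have $\lambda_1<0.$ Suppose $\lambda_2\le0.$ For $0<s\le1,$ let
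\[
\Pi_s=(1-s)P_*+s\Pi,\qquad\Omega_s=\{P>\Pi_s(\theta)\}\cup\{x_0\}.
\]
These are $C^{2,\alpha}$ discs that shrink to $x_0$ as $s\to0,$ and $\Omega_1=\Omega.$ So, for some $s,$ the second Dirichlet eigenvalue of $L$ on $\Omega_s$ is zero. Let $\varphi$ be a corresponding eigenfunction, and let $\varphi_1>0$ be a first eigenfunction on $\Omega_s.$ Put $w=I\varphi$ and $w_1=I\varphi_1.$ By~\eqref{eq:HI}, we have $\HH w=0,$ while $\HH w_1$ is positive and decreasing in $P.$

Let $g(\theta)$ and $g_1(\theta)>0$ be the values of $w$ and $w_1$ on $\partial\Omega_s.$ Both $w_P$ and $\partial_Pw_1$ vanish there. Differentiating $w_P=0$ along the boundary gives $w_{P\theta}=-\Pi_s'w_{PP},$ and hence
\[
g+g''=-\bigl(q^4+(\Pi_s')^2\bigr)w_{PP}=\bigl(q^4+(\Pi_s')^2\bigr)\frac{\varphi_P}q.
\]
So, $g+g''$ has the sign of the inner normal derivative of $\varphi.$ It does not vanish identically, by unique continuation. By Courant's theorem, $\varphi$ has two nodal domains. By the Jordan curve theorem, its normal derivative therefore cannot take alternating strict signs at four boundary points. After possibly changing the sign of $\varphi,$ the function $g$ satisfies the hypothesis of Lemma~\ref{lem:signs}.

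Let $\kappa$ be the largest number for which there is $z\in\R^2$ with
\[
g-\kappa g_1+z\cdot n\ge0.
\]
The maximum exists by compactness. Fix such a $z,$ and let $C\subset S^1$ be the set where equality holds. The origin lies in the convex hull of $n(C).$ Otherwise, a small change of $z$ would make the inequality strict. So, there is a probability measure $\nu$ on $C$ with $\int n\,d\nu=0.$ By Lemma~\ref{lem:signs}, we have $\kappa\int g_1\,d\nu=\int g\,d\nu\ge0.$ Thus $\kappa\ge0.$

Define
\[
W=w-\kappa w_1+\left(1-\frac P{P_*}\right)z\cdot n
\]
and
\[
\zeta=-qP(W/P)_P=\varphi-\kappa\varphi_1+\frac qP(w-\kappa w_1+z\cdot n).
\]
On $\partial\Omega_s,$ the function $\zeta$ is nonnegative and vanishes on $C.$ By~\eqref{eq:int2}, we have $L^*\zeta\ge0$ away from $x_0,$ strictly if $\kappa>0.$ Since $\zeta$ is Lipschitz, the inequality holds weakly in $\Omega_s.$ Test it with the negative part of $\zeta,$ and use Proposition~\ref{prop:dual} and the strong maximum principle. We find that either $\zeta>0$ in $\Omega_s,$ or $\zeta$ is a solution of $L^*\zeta=0$ that vanishes on $\partial\Omega_s.$ In the second case, $\kappa=0$ and $g=-z\cdot n,$ which contradicts $g+g''\not\equiv0.$

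So, $\zeta>0.$ Since $W$ vanishes at $P=P_*,$ it follows that $W>0$ on $\partial\Omega_s.$ On $C,$ we have $W=-(P/P_*)\,z\cdot n.$ Hence $z\cdot n<0$ on $C,$ which contradicts $\int n\,d\nu=0.$
\end{proof}

\subsection{Continuation to the disc}
\begin{proof}[Proof of Theorem~\ref{thm:peak}]
Join $\Omega$ to the unit disc $\mathbb D$ by the ovals $\Omega^t=(1-t)\Omega+t\mathbb D,$ $t\in[0,1],$ and identify them by a smooth family of diffeomorphisms. Let $\mathcal S$ be the set of pairs $(t,u)$ such that $u$ is a solution on $\Omega^t$ with one critical point, with the $C^2$ topology.

By Lemma~\ref{lem:oval}\ref{it:single}, having one critical point is an open condition on solutions. So, by Proposition~\ref{prop:second}, the implicit function theorem and Schauder estimates, the projection $\mathcal S\to[0,1]$ is a local homeomorphism.

We claim that $\mathcal S$ is compact. By Proposition~\ref{prop:known}\ref{it:gs} and the bound $\max u\ge1,$ any sequence in $\mathcal S$ has a subsequence that converges in $C^2$ to a solution $u$ on some $\Omega^t.$ By Lemma~\ref{lem:oval}\ref{it:single}, the limit satisfies $P\ge\min\Pi>0.$ By~\eqref{eq:CH}, the potentials of the operators $L^*$ converge uniformly. So, $L^*\ge0$ for the limit as well.

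Suppose $u$ has a degenerate critical point, and let $e\ne0$ lie in the kernel of the Hessian there. Then $\partial_eu$ has at least four alternating sectors at this point, and hence at least three nodal domains. On the boundary, $\partial_eu$ has exactly two zeros. So, it vanishes on the entire boundary of some nodal domain. Restrict $\partial_eu/P$ to this nodal domain and extend it by zero. The first identity of Lemma~\ref{lem:intertwine} uses only that $P>0.$ It shows that the quadratic form of $L^*$ vanishes on the resulting function. This function is thus a first eigenfunction of $L^*$ that vanishes on an open set, which is impossible.

So, all critical points of $u$ are nondegenerate. Each of them is a limit of critical points of the sequence, and hence there is only one. The claim follows.

Therefore, $\mathcal S\to[0,1]$ is a finite covering. By Proposition~\ref{prop:known}\ref{it:disc}, it has one sheet. The eigenvalue inequalities are Proposition~\ref{prop:second}.
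\end{proof}

\section{Ovals with an axis of symmetry}\label{sec:axis}

In this section, $u$ is a solution on an oval that is symmetric about $\{x_2=0\}.$ By Proposition~\ref{prop:known}\ref{it:gnn}, we have $0<\theta<\pi$ where $x_2>0.$ So, the critical points lie on the axis, and by analyticity there are finitely many. At each of them, $u_{12}=0$ by symmetry, and $u_{22}<0$ by the Hopf lemma.

By~\eqref{eq:Y}, we may normalize $Y_2=0$ on the axis. Along the upper boundary arc, $dY_2=P\,dx_2,$ and $x_2$ first increases and then decreases. So, $Y_2>0$ on the open upper arc.

\begin{lemma}\label{lem:height}
At every critical point, $F(u)>0.$
\end{lemma}

\begin{proof}
Suppose $F(u(\bar x))\le0$ at a critical point $\bar x.$ Then $F(u)\le0$ wherever $u\le u(\bar x).$ On a short vertical segment above $\bar x,$ we have $u_1=O(x_2^2),$ so
\[
\partial_2Y_2=F(u)+\tfrac12(u_1^2-u_2^2)<0.
\]
Thus $Y_2<0$ on this segment. Follow the flow of $-\nabla u$ from one of its points. Along the flow, $x_2$ increases and $dY_2=(F(u)-q^2/2)\,dx_2<0.$ So, the flow reaches the upper boundary arc at a point where $Y_2<0,$ a contradiction.
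\end{proof}

Let $c_1>0$ be the least value of $F(u)$ at a critical point. For $0<c\le c_1,$ define
\[
\Xi_c=Y_2-cx_2+a(c)-A(c,u)\qquad\text{on }R_c=\{x_2\ge0,\ P\ge c,\ u\le M(c)\}\subset\overline\Omega.
\]
Writing $k=q(c,u),$ we have
\begin{equation}\label{eq:Xi}
\partial_1\Xi_c=-u_1(u_2+k),\qquad\partial_2\Xi_c=\tfrac12\bigl(u_1^2-(u_2+k)^2\bigr).
\end{equation}

\begin{lemma}\label{lem:Xi}
For $0<c<c_1,$ we have $\Xi_c\ge0$ on $R_c.$
\end{lemma}

\begin{proof}
The inequality is clear on the axis. We prove it next where $P=c.$ For $0\le\theta\le\pi,$ let $\gamma(\theta)$ be the boundary point with normal angle $\theta$ if $\Pi(\theta)\ge c,$ and the point with hodograph coordinates $(c,\theta)$ otherwise. By Lemma~\ref{lem:oval}\ref{it:lower}, this is a Lipschitz curve that contains $\{P=c,\ x_2\ge0\}.$ Its endpoints lie on the axis. Along $\gamma,$ put
\[
N=Y_2-cx_2+\bigl(a(c)-A(c,u)\bigr)\sin\theta.
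\]
By~\eqref{eq:Y}, almost everywhere,
\[
N'=\bigl(a(c)-A(c,u)+\rho\max(\Pi-c,0)\bigr)\cos\theta.
\]
Since $N(0)=N(\pi)=0,$ it follows that $\Xi_c\ge N\ge0$ along $\gamma.$

Suppose $\Xi_c$ has a negative minimum at $y\in R_c.$ Then $y_2>0$ and $P(y)>c.$ Along $\partial\Omega,$ we have $d\Xi_c=(P-c)\,dx_2,$ and $x_2$ has no local minimum on the open upper arc. So, $y\in\Omega.$

Suppose $u(y)=M(c).$ Along this level set too, $d\Xi_c=(P-c)\,dx_2,$ so $u_1(y)=0.$ Then~\eqref{eq:Xi} gives $\partial_2\Xi_c(y)=-u_2^2/2<0.$ Points just above $y$ belong to $R_c,$ which is a contradiction.

Thus $y$ is an interior point of $R_c,$ and~\eqref{eq:Xi} gives $\nabla u(y)=(0,-k).$ Let $v(x_2)$ solve $v'=-q(c,v)$ with $v(y_2)=u(y).$ Then $v''+f(v)=0,$ and $u-v$ vanishes at $y$ to finite order at least two. Let $\eta$ be its leading Taylor polynomial, which is harmonic. Since $u_2+k=\partial_2(u-v)+O(|u-v|),$ the leading term of $\nabla\Xi_c$ at $y$ is
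\[
\left(-\eta_1\eta_2,\ \tfrac12(\eta_1^2-\eta_2^2)\right).
\]
This field is nonzero and has divergence $-\eta_2\Delta\eta=0.$ So, the leading term of $\Xi_c-\Xi_c(y)$ is a non-constant homogeneous harmonic polynomial. It changes sign, and $y$ is not a minimum.
\end{proof}

\begin{prop}\label{prop:one}
The solution $u$ has only one critical point.
\end{prop}

\begin{proof}
Suppose there are at least two, and let $\bar x$ be one with $F(u(\bar x))=c_1.$ If $u_{11}(\bar x)<0,$ an adjacent critical point on the axis would be lower. So, $u_{11}(\bar x)\ge0.$

We claim that $P$ increases strictly along some zero arc of $u_1$ that leaves $\bar x$ into $\{x_2>0\}.$ If $u_{11}(\bar x)>0,$ there is one such arc, and $P$ has a nondegenerate minimum at $\bar x.$ If $u_{11}(\bar x)=0,$ at least four zero arcs leave $\bar x,$ and none lies in the axis. By symmetry, two adjacent ones lie in $\{x_2>0\}.$ The function $\theta-\pi/2$ changes sign in opposite directions across them. By~\eqref{eq:CR}, the function $P$ increases along one of the two.

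Near $\bar x,$ the coordinate $x_2$ increases along this analytic arc, and $u$ decreases. Since $P>c_1$ there, we have $-u_2>q(c_1,u).$ By~\eqref{eq:Xi}, the function $\Xi_{c_1}$ decreases strictly along the arc from $\Xi_{c_1}(\bar x)=0.$ So, there is a point $y$ with
\[
y_2>0,\qquad P(y)>c_1,\qquad u(y)<M(c_1),\qquad\Xi_{c_1}(y)<0.
\]
For $c$ slightly less than $c_1,$ we have $y\in R_c$ and $\Xi_c(y)<0.$ This contradicts Lemma~\ref{lem:Xi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:axis}]
Combine Proposition~\ref{prop:one} and Theorem~\ref{thm:peak}.
\end{proof}

\end{document}
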